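\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{azero}{A0}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vep}{\varepsilon}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\smax}{\sigma_{\max}}
\newcommand{\dn}[1]{\|#1\|_\diamond}
\newcommand{\mn}[1]{\|#1\|_{\mathrm m}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}

\title{Guarantees of Unregularized Gradient Descent for Matrix Completion\\ with Sampling Complexity Linear in the Rank}
\author{Claude}
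\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyze nonconvex algorithms for matrix completion without regularization, trimming or resampling. Let $X$ be an $n\times n$ matrix of rank $r$, incoherence $\mu_0$ and condition number $\kappa$, whose entries are revealed independently, $m$ of them on average. We first show that factored gradient descent, alternating least squares, iterative hard thresholding and Riemannian gradient descent, all started by one step hard thresholding, converge linearly to $X$ with high probability once
\[
m\geq C_\kappa\,\mu_0nr\log(n).
\]
For bounded $\kappa$ this is the information theoretic order. We then dispense with both the spectral initialization and the knowledge of the rank. From small random factors of any width $k\geq 2r$, gradient descent reaches relative error $\epsilon$ with high probability once
\[
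m\geq C\mu_0nr\,\big(\kappa\log(n/\epsilon)\big)^{C}.
\]
Earlier bounds for gradient descent grow like $r^2$ in the first setting and like $r^9$ in the second. The proofs rest on a submultiplicative matrix norm, built from the observed set, in which the sampling error is small for all matrices simultaneously.
\end{abstract}

\section{Introduction}
In matrix completion, a matrix $X\in\R^{n\times n}$ of rank $r$ is to be determined from its entries on a random set $\Omega$. This is possible only if the singular vectors of $X$ are spread out. The following condition of Cand\`es and Recht \cite{CR} is our only assumption on $X$.
\begin{azero}
In the reduced singular value decomposition (SVD) $X=U\Sigma V^*$, every row of $U$ and of $V$ has Euclidean norm at most $\sqrt{\mu_0r/n}$.
\end{azero}
Under \textbf{A0}, order $\mu_0nr\log(n)$ entries are necessary \cite{CT}, and they suffice for nuclear norm minimization \cite{Hariri,Yan}. Large problems are solved by simpler means. The simplest is gradient descent on
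\begin{equation}\label{eq:loss}
f(L,R)=\frac1{2p}\|\cP_\Omega(LR^*-X)\|_F^2,\qquad L,R\in\R^{n\times k},
\end{equation}
where $\cP_\Omega$ sets the entries outside $\Omega$ to zero and $p$ is the sampling rate. Often the factors start small and random, and the width $k$ exceeds the unknown rank. For $k=n$, every matrix that agrees with the data arises from a global minimizer of \eqref{eq:loss}. Gradient descent is nevertheless observed to select a low rank one \cite{Gun}.

It has remained open whether this procedure needs substantially more entries than the convex program. The iterates depend on $\Omega$, and $\cP_\Omega$ has no restricted isometry property over all low rank matrices. Existing analyses either change the algorithm, or control the dependence at the price of extra powers of $r$. The same difficulty arises for other methods. For Riemannian gradient descent started by one step hard thresholding, Wei, Cai, Chan and Leung \cite{WCCL} proved that $O(n^{1.5}r\log^{1.5}(n))$ entries suffice, and asked whether $O(nr\,\mathrm{polylog}(n))$ do.

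{\it For bounded $\kappa$, we prove that four standard nonconvex algorithms, with no modification, succeed from $O(\mu_0nr\log(n))$ entries after one step hard thresholding. We then prove that gradient descent on \eqref{eq:loss}, from a small random start of any width $k\geq2r$, reaches any inverse polynomial accuracy from $O(\mu_0nr\,\mathrm{polylog}(n))$ entries.}

\subsection{Notations and Organization of the Manuscript}
Section~\ref{sec:main} states the algorithms and the results and compares them with earlier work. Section~\ref{sec:proofs} proves the theorems, and Sec.~\ref{sec:concl} lists what is left open. The appendices contain two quoted results and the proofs of the technical lemmas.

We write $\|Z\|$, $\|Z\|_F$ and $\|Z\|_\infty$ for the spectral norm, the Frobenius norm and the largest absolute entry of $Z$. Its transpose, pseudoinverse, $i$-th row and $r$-th singular value are $Z^*$, $Z^\dagger$, $Z^{(i)}$ and $\sigma_r(Z)$. The orthogonal projector onto its column space is $P_Z$, and
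\[
\wh Z=\begin{bmatrix}0&Z\\Z^*&0\end{bmatrix}.
\]
The entrywise product is $\circ$. We put $\smax=\|X\|$, $\smin=\sigma_r(X)$ and $\kappa=\smax/\smin$. The tangent spaces of the rank $r$ manifold at $X$ and at an iterate $X_t$ are $T$ and $T_t$, so that $\cP_T(Z)=Z-(I-UU^*)Z(I-VV^*)$. The letters $C$ and $c$ denote large and small positive absolute constants, which may differ from line to line. Throughout, $n\geq2$.

\section{Algorithms and Main Results}\label{sec:main}
We use the Bernoulli model: each index belongs to $\Omega$ independently with probability $p\leq1$. We set
\[
m=pn^2,\qquad \cD=p^{-1}\cP_\Omega-\cI .
\]
For an iterate $X_t$, the error and the rescaled residual are
\[
E_t=X-X_t,\qquad G_t=p^{-1}\cP_\Omega(E_t)=E_t+\cD(E_t).
\]
Our main subject is Alg.~\ref{alg:gd}. It has no term that balances the two factors and no step that enforces incoherence.

\begin{algorithm}[ht]
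\caption{Gradient Descent (GD)}\label{alg:gd}
\begin{algorithmic}
\STATE\textbf{Input}: $L_0,R_0\in\R^{n\times k}$ and a stepsize $\eta/\smax$
\FOR{$t=0,1,\ldots$}
\STATE 1. $X_t=L_tR_t^*$ and $G_t=p^{-1}\cP_\Omega(X-X_t)$
\STATE 2. $L_{t+1}=L_t+(\eta/\smax)\,G_tR_t$
\STATE 3. $R_{t+1}=R_t+(\eta/\smax)\,G_t^*L_t$
\ENDFOR
\end{algorithmic}
\end{algorithm}

We also treat three methods whose iterates have rank $r$. Let $\cH_r$ denote best rank $r$ approximation.
\begin{itemize}
\item \emph{Iterative hard thresholding} (IHT), or singular value projection \cite{JMD}: $X_{t+1}=\cH_r(X_t+G_t)$.
\item \emph{Riemannian gradient descent} (RGrad) \cite{Van,WCCL}:
\[
X_{t+1}=\cH_r\big(X_t+a_t\cP_{T_t}(G_t)\big),\qquad a_t=\frac{\|\cP_{T_t}(G_t)\|_F^2}{p^{-1}\|\cP_\Omega\cP_{T_t}(G_t)\|_F^2},
\]
with $a_t=1$ if $\cP_{T_t}(G_t)=0$.
\item \emph{Alternating least squares} (ALS): $X_{t+1}$ minimizes $\|\cP_\Omega(Z-X)\|_F$ subject to $Z=ZP_{X_t^*}$ for even $t$, and subject to $Z=P_{X_t}Z$ for odd $t$. This is exact minimization of \eqref{eq:loss} over $L$ and $R$ in turn, with $k=r$.
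\end{itemize}
All four algorithms use the whole of $\Omega$ in every iteration.

\subsection{A Norm Adapted to the Sampling Operator}
The next theorem is the only fact about $\Omega$ that we need. For $\nu\geq1$, call a set $\cM$ of $r\times r$ matrices \emph{$\nu$-thin} if its elements have spectral norm at most one and, for every $0<u\leq1$, it can be covered by at most $(\nu/u)^4$ spectral norm balls of radius $u$.

\begin{theorem}[Adapted Norm]\label{thm:norm}
Fix $X$ satisfying \textbf{A0}, a $\nu$-thin set $\cM$ and $0<\vep\leq1$. Suppose $m\geq C\vep^{-2}\mu_0nr\log(n)$. With probability at least $1-n^{-10}$ there is a norm $\dn{\cdot}$ on $\R^{n\times n}$, depending on $\Omega$, such that for all $A,B\in\R^{n\times n}$ and $M\in\cM$,
\begin{gather}
\|A\|\leq\dn{A}=\dn{A^*}\leq n^5\|A\|,\qquad \|A\|_\infty\leq\frac{\mu_0r}{n}\dn A,\qquad \dn{AB}\leq\dn A\dn B,\label{eq:N1}\\
\max\big\{\dn{\cD(A)B},\ \dn{B\cD(A)}\big\}\leq\vep\dn A\dn B,\label{eq:N2}\\
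\dn{UV^*}\leq C,\qquad\dn X\leq C\smax,\qquad\dn{X^\dagger}\leq C/\smin,\qquad\dn{UMU^*}\leq C\nu.\label{eq:N3}
\end{gather}
\end{theorem}

Inequality \eqref{eq:N2} holds for all matrices, including those that depend on $\Omega$. It therefore does the work of a restricted isometry property. Matrices on which sampling behaves badly have a large adapted norm, while sums, products and sampling errors formed from $X$ do not.

\subsection{Initialization and Recovery Guarantees}
\subsubsection{Initialization via One Step Hard Thresholding}
Let $\wt X=\cH_r(p^{-1}\cP_\Omega(X))$, with reduced SVD $\wt U\wt\Sigma\wt V^*$.

\begin{theorem}[Recovery Guarantee I]\label{thm:one}
Let $X$ satisfy \textbf{A0}. Each of the following holds with probability at least $1-n^{-10}$.
\begin{enumerate}
\item[(a)] If $m\geq C\kappa^2\mu_0nr\log(n)$, then IHT, RGrad and ALS started at $X_0=\wt X$ are well defined and satisfy
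\[
\|X_t-X\|\leq2^{-t}\smin\qquad\text{for all }t\geq0.
\]
\item[(b)] Fix $0<\eta\leq1/4$. If $m\geq C\kappa^6\mu_0nr\log(n)$, then GD started at $L_0=\wt U\wt\Sigma^{1/2}$, $R_0=\wt V\wt\Sigma^{1/2}$ satisfies
\[
\|X_t-X\|\leq\Big(1-\frac{\eta}{4\kappa}\Big)^t\smin\qquad\text{for all }t\geq0.
\]
\end{enumerate}
The same bounds, multiplied by $\mu_0r/n$, hold for $\|X_t-X\|_\infty$.
\end{theorem}

Part (a) answers the question of \cite{WCCL} for RGrad, in the Bernoulli model, and does not need the spikiness assumption made there.

\subsubsection{Initialization via Small Random Factors}
In the next theorem the starting point carries no information about $U$, $V$ or $r$.

\begin{theorem}[Recovery Guarantee II]\label{thm:two}
There is an absolute constant $C_0$ with the following property. Let $X$ satisfy \textbf{A0}, let $k\geq r$, $0<\xi<1$ and $0<\alpha\leq n^{-C_0\kappa}$, and put
\[
\Gamma=\frac{k}{(k-r+1)\,\xi}\;\kappa\log(1/\alpha).
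\]
Let the entries of $L_0,R_0\in\R^{n\times k}$ be independent $N(0,\alpha^2\smax/k)$ variables, independent of $\Omega$. Suppose
\[
m\geq\Gamma^{C_0}\mu_0nr,\qquad0<\eta\leq\Gamma^{-C_0},
\]
and let $t_*=\lceil7\kappa\log(1/\alpha)/\eta\rceil$. With probability at least $1-2n^{-10}-2\xi^{k-r+1}$, GD satisfies
\[
\|X_t-X\|_F\leq\sqrt\alpha\,\smax\qquad\text{for }t_*\leq t\leq2t_*.
\]
If $k=r$, then on the same event $\|X_t-X\|_F\leq(1-\frac\eta{4\kappa})^{t-t_*}\sqrt\alpha\,\smax$ for all $t\geq t_*$.
\end{theorem}

For $k\geq2r$ we have $k/(k-r+1)\leq2$. The choices $\alpha=\min\{\epsilon^2,n^{-C_0\kappa}\}$ and $\xi=1/\log(2n)$ then give the bound in the abstract. With $\eta=\Gamma^{-C_0}$, the number of iterations is polynomial in $\kappa\log(n/\epsilon)$. Neither quantity grows with the width, so the unconstrained case $k=n$ is included. For $k=r$ the recovery is exact, but the factor $k/(k-r+1)$ makes the sampling bound polynomial in $r$.

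\subsection{Related Work}
For gradient descent with spectral initialization and no incoherence regularizer, Ma, Wang, Chi and Chen \cite{MWCC} obtained $O(\mu_0^3nr^3\log^3(n))$ for well conditioned positive semidefinite matrices by a leave-one-out argument. Chen, Liu and Li \cite{CLL} reduced this to $O(\mu_0^2\kappa^{14}nr^2\log(n))$ and covered rectangular matrices, using a balancing term. Ding and Chen \cite{DC} analyzed IHT without resampling, and the best bound for IHT listed in \cite[Table~1]{CLY} is $O(\mu_0^2\kappa^4nr^2\log(n))$. The analyses of alternating minimization in \cite{JNS,Hardt} draw fresh samples in each iteration. St\"oger and Zhu \cite{SZ} reached linear dependence on $r$ for gradient descent when the measurements are Gaussian.

Cai, Lu and You \cite{CLY} recently proved that $O(\mu_0nr\log(n)\log(n\kappa))$ entries suffice for Riemannian gradient descent, and $O(\mu_0nr\log(n)\log(2\mu_0r\kappa))$ for a Gauss--Newton method. They use a multiscale initialization with independent batches of entries. Their bounds are better than Thm.~\ref{thm:one} when $\kappa$ is large. They also show that $\wt X$ can be inaccurate, in a combination of spectral, row and entrywise norms, unless $m$ is at least of order $\kappa^2\mu_0nr$.

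Small initialization was analyzed under the restricted isometry property in \cite{LMZ,SS,SSX}. For matrix completion, Kim and Chung \cite{KC} treated rank one. The closest result to Thm.~\ref{thm:two} is due to Ma and Fattahi \cite{MF}. They treat positive semidefinite matrices, allow overparameterization, and need order $nr^9$ entries up to logarithmic factors when $\mu_0$ and $\kappa$ are bounded.

Several ingredients of our proofs are known. Cand\`es and Tao \cite{CT} bounded the terms of a Neumann series by trace moments whose order is inversely proportional to the degree. Hariri \cite{Hariri} reached the optimal rate for those terms by combining a cumulant expansion, a connectivity count, and a matrix unit construction credited there to Albar, Junge and Zhao. Lemma~\ref{lem:graph} is that argument, stated for the branching graphs which nonlinear iterations produce. The new step is to turn these estimates, which reach only degree $O(\log n)$, into one norm that controls all degrees and all iterations. In the proof of Thm.~\ref{thm:two}, the comparison of the first iterations with the power method, the splitting into a signal and a nuisance part, and the symmetrization follow \cite{LMZ,SS,SSX}. The Riccati form of the fully observed flow is also known; see \cite{Tar}.

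\section{Proofs}\label{sec:proofs}
\subsection{Technical Lemmas}
The four lemmas of this subsection are proved in Appendix~\ref{app:lemmas}. Put $\beta=\mu_0r/n$. Under the hypothesis of Thm.~\ref{thm:norm} we have $1/n\leq\beta\leq\vep^2p\leq1$. Let $H$ be the random matrix with entries $\vep^{-1}(p^{-1}1_{(i,j)\in\Omega}-1)$, so that $\cD(A)=\vep H\circ A$. Call a family $(P_j)_{j\leq n}$ of deterministic square matrices \emph{admissible} if
\[
\Big\|\sum_jP_j\Big\|\leq1,\qquad\max\Big\{\max_j\|P_j\|,\ \Big\|\sum_jP_jP_j^*\Big\|,\ \Big\|\sum_jP_j^*P_j\Big\|\Big\}\leq\beta .
\]

\begin{lemma}[Sums over Graphs]\label{lem:graph}
Consider a directed graph on $\{1,\dots,v\}$ with $N$ edges which, ignoring directions, is a forest after the removal of at most one edge. Attach to each vertex $x$ an admissible family $(P^x_j)$, all of the same dimension. If $64N\beta\leq\vep^2p$, then
\[
\Big\|\E\sum_{j_1,\dots,j_v=1}^n\Big(\prod_{\text{edges }(x,y)}H_{j_xj_y}\Big)P^1_{j_1}P^2_{j_2}\cdots P^v_{j_v}\Big\|\leq\beta^{-1}.
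\]
\end{lemma}

The other three lemmas are deterministic. They hold for any norm satisfying \eqref{eq:N1}--\eqref{eq:N3}. Define the \emph{multiplier norm}
\[
\mn\Delta=\sup_{\dn B\leq1}\max\{\dn{\Delta B},\dn{B\Delta}\}.
\]
It is submultiplicative and invariant under transposition, and \eqref{eq:N2} says that $\mn{\cD(A)}\leq\vep\dn A$. Also $\|\Delta\|\leq\mn\Delta\leq\dn\Delta$, where the first inequality holds because $\|\Delta\|^2$ is an eigenvalue of $B\mapsto\Delta^*\Delta B$.

For $F\in\R^{n\times r}$ and $M\in\R^{r\times r}$ we set $\dn F=\dn{F^*}=\dn{FU^*}$ and $\dn M=\dn{UMU^*}$. For a block matrix we add the norms of the blocks, and for a complex matrix those of the real and imaginary parts. These extensions are submultiplicative and lie between $\|\cdot\|$ and $Cn^5\|\cdot\|$. By \eqref{eq:N3}, the matrices $U$, $V$, $I_r$, $\Sigma/\smax$ and $\smin\Sigma^{-1}$ have adapted norm at most $C$.

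\begin{lemma}[Hard Thresholding]\label{lem:ht}
If $\mn\Delta\leq c\smin$, then $Z=\cH_r(X+\Delta)$ is unique, has rank $r$, and satisfies
\[
\dn{Z-X}\leq C\mn\Delta,\qquad\dn{P_Z-UU^*}+\dn{P_{Z^*}-VV^*}\leq C\mn\Delta/\smin .
\]
\end{lemma}
In particular the lemma applies, with $\Delta=Z-X$, to every $Z$ of rank at most $r$ with $\dn{Z-X}\leq c\smin$. Taking $\Delta=\cD(X)$ gives, for $\vep\leq c/\kappa$,
\begin{equation}\label{eq:init}
\dn{\wt X-X}\leq C\vep\smax,\qquad\dn{\wt U\wt U^*-UU^*}+\dn{\wt V\wt V^*-VV^*}\leq C\kappa\vep.
\end{equation}

Whenever GD is discussed we rescale so that $\smax=1$, and we assume $0<\eta\leq1/4$. Put $D=I-2\eta\Sigma$ and $\lambda=1-\eta/\kappa$. The next two lemmas assume that, for some $\gamma\geq1$,
\begin{equation}\label{eq:gamma}
\dn{D^j}\leq\gamma\lambda^j\qquad\text{for all }j\geq0 .
\end{equation}
To arrange this, write $D/\lambda=e^{-\eta\Theta_0}$ with $\Theta_0$ diagonal and $\kappa^{-1}I\preceq\Theta_0\preceq4I$. The curve $e^{-x\Theta_0}$, $x\geq0$, has length at most $4\kappa$. Hence $\cM_0=\{(D/\lambda)^j:j\geq0\}$ is $(5\kappa)^{1/4}$-thin, and can be used in Thm.~\ref{thm:norm}.

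\begin{lemma}[Local Convergence of Gradient Descent]\label{lem:local}
Assume \eqref{eq:gamma}. Let $\delta=c/(\gamma^2\kappa)$, $\vep\leq\delta$ and $0\leq\omega\leq\delta$. For GD of any width $k\geq r$ put
\[
e_t=\dn{E_t},\qquad b_t=\dn{L_tL_t^*-U\Sigma U^*}+\dn{R_tR_t^*-V\Sigma V^*}.
\]
\begin{enumerate}
\item[(a)] Suppose that for $t_1\leq t\leq t_2$ we have $e_t,b_t\leq\delta$, and $X_t$ is within $\omega$ of a matrix of rank at most $r$ in the adapted norm. Then, for these $t$,
\[
e_t\leq C\gamma^2\Big(1-\frac\eta{4\kappa}\Big)^{t-t_1}e_{t_1}+C\omega.
\]
\item[(b)] If $k=r$, $e_{t_1}\leq\delta^2$ and $b_{t_1}\leq\delta/2$, then this bound holds with $\omega=0$ for all $t\geq t_1$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Factors of the Spectral Estimate]\label{lem:factors}
Assume \eqref{eq:gamma} and $\vep\leq c(\gamma^2\kappa)^{-2}$. Then
\[
\dn{\wt U\wt\Sigma\wt U^*-U\Sigma U^*}+\dn{\wt V\wt\Sigma\wt V^*-V\Sigma V^*}\leq C\gamma^2\kappa\vep,\qquad\dn{\wt U\wt V^*-UV^*}\leq C\gamma^2\kappa^2\vep .
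\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:norm}}
Let $\mathbf 1$ be the $n\times n$ matrix of ones. For $h\in\{H,H^*,\mathbf 1\}$ define a trilinear operation on $\R^{n\times r}$ by
\begin{equation}\label{eq:bracket}
[F,G,K]_h=\big(h\circ(FG^*)\big)K,\qquad\text{so that}\qquad[F,G,K]_h^{(i)}=F^{(i)}\sum_jh_{ij}\,G^{(j)*}K^{(j)}.
\end{equation}
The entries of $h$ are at most $1/(\vep p)\leq n$ in absolute value. Therefore
\begin{equation}\label{eq:crude}
\|[F,G,K]_h\|_F\leq n\|F\|_F\|G\|_F\|K\|_F .
\end{equation}
We shall find a bounded subset of $\R^{n\times r}$ that is closed under the three operations.

For $j\geq1$ let $\mathcal N_j$ be the set of centers of a cover of $\cM$ by at most $(2^j\nu)^4$ balls of radius $2^{-j}$, each of which meets $\cM$. Let $\mathcal N_0=\{0\}$. For each $M\in\mathcal N_j$ choose a parent $M'\in\mathcal N_{j-1}$ with $\|M-M'\|\leq3\cdot2^{-j}$. The \emph{generators} are
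\[
\frac U2,\qquad\frac V2,\qquad\frac{U\Sigma}{2\smax},\qquad\frac{\smin U\Sigma^{-1}}2,\qquad\frac{2^{j/2}}{6\nu}U(M-M')\quad(j\geq1,\ M\in\mathcal N_j).
\]
They satisfy
\begin{equation}\label{eq:gen}
\sum_Q\|Q\|^{10}\leq4\cdot2^{-10}+\sum_{j\geq1}(2^j\nu)^4\,2^{-5j}(2\nu)^{-10}\leq1,\qquad\|Q^{(i)}\|\leq\sqrt\beta\,\|Q\| .
\end{equation}
A \emph{monomial} is a formal expression built from generators by the operations \eqref{eq:bracket}. Its length $|F|$ is the number of occurrences of generators, and its weight $w(F)$ is the product of their spectral norms. Let $d=\lceil10\log(n)\rceil$.

\begin{lemma}\label{lem:short}
With probability at least $1-n^{-10}$, for all monomials $F,G$ of length at most $d$ and all $h$, the three linear maps
\[
Z\mapsto[Z,F,G]_h,\qquad Z\mapsto[F,Z,G]_h,\qquad Z\mapsto[F,G,Z]_h
\]
have norm at most $24^{|F|+|G|}$ on $(\R^{n\times r},\|\cdot\|_F)$.
\end{lemma}
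\begin{proof}
A monomial $F$ with $a=(|F|-1)/2$ operations has rows of the form
\begin{equation}\label{eq:rows}
F^{(j_0)}=\sum_{j_1,\dots,j_a}\Big(\prod_{\text{edges }(x,y)}H_{j_xj_y}\Big)\,Q^{(j_0)}P^1_{j_1}\cdots P^a_{j_a}.
\end{equation}
Here the edges form a forest on $\{0,\dots,a\}$, each $P^x_j$ equals $Q_1^{(j)*}Q_2^{(j)}$ for two generators depending on $x$, and each occurrence of a generator in $F$ is used once. This follows by induction from \eqref{eq:bracket}. Indeed, in $[F,G,K]_h$ the vertices $0$ of $G$ and of $K$ merge into one new vertex. That vertex is joined to the vertex $0$ of $F$ by a suitably directed edge, or by no edge if $h=\mathbf 1$. By \eqref{eq:gen}, the family $(Q_1^{(j)*}Q_2^{(j)})_j$ is $\|Q_1\|\|Q_2\|$ times an admissible family.

Let $s=|F|+|G|$ and $q=\lceil d/s\rceil+4$, so that $q\geq5$ and $d\leq qs\leq11d$. Write $f_i=F^{(i)*}$ and $g_j=G^{(j)*}$. The first map multiplies row $i$ by $\sum_jh_{ij}f_jg_j^*$. The second has the block matrix $(h_{ij}g_jf_i^*)_{ij}$. The third is multiplication by $(h_{ij}f_i^*g_j)_{ij}$. Since $\|A\|^{2q}\leq\tr(AA^*)^q$, the $2q$-th powers of their norms are at most, respectively,
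\begin{align*}
&\sum_{i,j_1,\dots,j_{2q}}\Big(\prod_{u=1}^{2q}h_{ij_u}\Big)\tr\prod_{u=1}^q(f_{j_{2u-1}}g_{j_{2u-1}}^*)(g_{j_{2u}}f_{j_{2u}}^*),\\
&\sum_{i_1,j_1,\dots,i_q,j_q}\Big(\prod_{u=1}^qh_{i_uj_u}h_{i_{u+1}j_u}\Big)\tr\prod_{u=1}^q(f_{i_u}f_{i_u}^*\otimes I_r)(I_r\otimes g_{j_u}g_{j_u}^*),\\
&\sum_{i_1,j_1,\dots,i_q,j_q}\Big(\prod_{u=1}^qh_{i_uj_u}h_{i_{u+1}j_u}\Big)\tr\prod_{u=1}^q(f_{i_u}f_{i_u}^*)(g_{j_u}g_{j_u}^*),
\end{align*}
where $i_{q+1}=i_1$. Substitute \eqref{eq:rows} for each of the $2q$ copies of $f$ and of $g$. Every summation index then carries exactly one factor $Q_1^{(j)*}Q_2^{(j)}$, tensored with $I_r$ in the second sum. The only exception is $i$ in the first sum. To it we attach the admissible family $I_r/n$, at the cost of a factor $n$.

The resulting graph is a star or a cycle with forests attached, or just a forest if $h=\mathbf 1$. It has at most $2q+2q(s-2)/2=qs\leq11d$ edges, so Lem.~\ref{lem:graph} applies. The traces are taken in dimension $r$ or $r^2$. Hence each of the three sums has expectation at most
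\[
n^2\beta^{-1}\big(w(F)w(G)\big)^{2q}\leq n^3\big(w(F)w(G)\big)^{10}.
\]
By Markov's inequality, a given map violates the claim with probability at most $n^3\,24^{-2d}(w(F)w(G))^{10}$.

If we forget which generators are used, the pair $(F,G)$ is described in prefix notation by a word of length $s+(s-2)/2$ in four symbols. There are at most $8^s$ such words. For each word, the sum of $(w(F)w(G))^{10}$ over the choices of generators is at most one, by \eqref{eq:gen}. The total failure probability is therefore at most $9n^3\,24^{-2d}\sum_{s\leq2d}8^s\leq11n^3\,9^{-d}\leq n^{-10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
On the event of Lem.~\ref{lem:short}, let $\cS=\cS_1\cup\cS_2$, where
\[
\cS_1=\{72^{-|F|}F:\ F\text{ a monomial},\ |F|\leq d\},\qquad\cS_2=\{Z\in\R^{n\times r}:\ \|Z\|_F\leq n^{-2}\}.
\]
Since $[Z,F,F]_{\mathbf 1}=ZF^*F$, a monomial of length at most $d$ has $\|F\|\leq24^{|F|}$. By induction from \eqref{eq:bracket} and the bound on the first map, its rows have norm at most $24^{|F|}\sqrt\beta$. So every element of $\cS$ has spectral norm at most one and rows of norm at most $\sqrt\beta$.

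We claim that $\cS$ is closed under the operations \eqref{eq:bracket}. There are three cases.
\begin{itemize}
\item All three arguments are in $\cS_1$, with total length $s$. If $s\leq d$, the result is in $\cS_1$. Otherwise Lem.~\ref{lem:short} bounds its Frobenius norm by $\sqrt n\,3^{-s}\leq n^{-2}$.
\item Two arguments are in $\cS_1$ and one is in $\cS_2$. The result is in $\cS_2$ by Lem.~\ref{lem:short}.
\item At least two arguments are in $\cS_2$. By \eqref{eq:crude}, the Frobenius norm of the result is at most $n\cdot\sqrt n\cdot n^{-4}\leq n^{-2}$.
\end{itemize}

Let $\dn\cdot$ be the norm whose unit ball is the closed convex hull of $\{\pm FG^*:F,G\in\cS\}$. This ball is invariant under transposition. Its elements have spectral norm at most one and entries at most $\beta$. It contains $n^{-4}xy^*$ for all unit vectors $x,y$, so the SVD gives $\dn A\leq n^5\|A\|$. For $A=FG^*$ and $B=KK'^*$ with $F,G,K,K'\in\cS$,
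\[
AB=[F,G,K]_{\mathbf 1}K'^*,\qquad\cD(A)B=\vep[F,G,K]_HK'^*,\qquad\cD(A)^*B=\vep[G,F,K]_{H^*}K'^*.
\]
Closure of $\cS$, bilinearity and transposition now give \eqref{eq:N1} and \eqref{eq:N2}.

Finally, $\dn{Q_1Q_2^*}\leq72^2$ for any two generators. This gives the first three bounds in \eqref{eq:N3}, and $\dn{U(M-M')U^*}\leq C\nu2^{-j/2}$ for $M\in\mathcal N_j$. Summing along the chain of parents gives $\dn{UMU^*}\leq C\nu$ on every $\mathcal N_j$, and hence on $\cM$ by continuity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:one}}
By \eqref{eq:N1} it suffices to bound $e_t=\dn{E_t}$. For part (a), apply Thm.~\ref{thm:norm} with $\cM=\{0\}$ and $\vep=c'/\kappa$, where $c'$ is a sufficiently small constant. By \eqref{eq:init}, $e_0\leq Cc'\smin$. As long as $e_t\leq c\smin$, Lem.~\ref{lem:ht} shows that $X_t$ has rank $r$, and that $P=P_{X_t}$ and $P'=P_{X_t^*}$ have adapted norm at most $C$.

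\medskip\noindent\textbf{IHT.} Here $X_{t+1}=\cH_r(X+\cD(E_t))$. Lemma~\ref{lem:ht} gives $e_{t+1}\leq C\vep e_t\leq e_t/2$.

\medskip\noindent\textbf{RGrad.} From $\cP_{T_t}(Z)=PZ+ZP'-PZP'$ we get $\dn{\cP_{T_t}(Z)}\leq C\mn Z$. Thus $\cP_{T_t}\cD\cP_{T_t}$ has norm at most $C\vep$ with respect to $\dn\cdot$, and its eigenvalues are at most $C\vep$ in absolute value. It is self-adjoint for the Frobenius inner product, so $|a_t-1|\leq C\vep$. Now $X_{t+1}=\cH_r(X+\Delta)$ with
\[
\Delta=-(\cI-\cP_{T_t})(E_t)+(a_t-1)\cP_{T_t}(E_t)+a_t\cP_{T_t}\cD(E_t),
\]
and
\[
(\cI-\cP_{T_t})(E_t)=(I-P)XX^\dagger X(I-P')=(I-P)E_tX^\dagger E_t(I-P').
\]
Lemma~\ref{lem:ht} gives $e_{t+1}\leq C(\vep+e_t/\smin)e_t\leq e_t/2$.

\medskip\noindent\textbf{ALS.} Put $d_t=\dn{X(I-P')}$ for even $t$ and $d_t=\dn{(I-P)X}$ for odd $t$. Then $d_0=\dn{E_0(I-P')}\leq Ce_0$. Let $t$ be even; the odd case is its transpose. The normal equation $(E_{t+1}+\cD(E_{t+1}))P'=0$ and the constraint together give
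\[
E_{t+1}=X(I-P')-\cD(E_{t+1})P'.
\]
By \eqref{eq:N2} this equation has a unique solution, and $e_{t+1}\leq2d_t$. So $P_+=P_{X_{t+1}}$ has adapted norm at most $C$. Multiplying the equation by $I-P_+$ yields
\[
(I-P_+)X=(I-P_+)X\,X^\dagger\,X(I-P')-(I-P_+)\cD(E_{t+1})P'.
\]
Hence $d_{t+1}\leq Cd_{t+1}d_t/\smin+C\vep d_t$, and by induction $d_{t+1}\leq d_t/2$. Together with $e_{t+1}\leq2d_t$, this proves (a).

\medskip\noindent\textbf{GD.} Apply Thm.~\ref{thm:norm} with $\cM=\cM_0$ and $\vep=c'\kappa^{-3}$. Then \eqref{eq:gamma} holds with $\gamma=C\kappa^{1/4}$, so $\delta$ is a constant multiple of $\kappa^{-3/2}$. For small $c'$, \eqref{eq:init} gives $e_0\leq C\vep\leq\delta^2$, and Lem.~\ref{lem:factors} gives $b_0\leq C\kappa^{3/2}\vep\leq\delta/2$. Lemma~\ref{lem:local}(b) proves (b), because $C\gamma^2e_0\leq1/\kappa$. \qed

\subsection{Proof of Theorem~\ref{thm:two}}
The factors grow by a factor $1/\alpha$, and different singular directions grow at different rates. A direct Gronwall comparison with the fully observed flow would therefore lose a power of $1/\alpha$. We instead split the iterate into a subspace, an $r\times r$ Gram matrix and a negligible remainder. The subspace is stable. The inverse of the Gram matrix obeys an affine recursion, which we solve from both ends of the time interval.

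Normalize $\smax=1$ and put
\[
\ell=\log(1/\alpha),\qquad\zeta=\Gamma^{-C_0/3},\qquad t_0=\lceil\ell/(4\eta)\rceil.
\]
Until the last paragraph all times lie in $[0,2t_*]$, so that $\eta t\leq15\Gamma$. Since $p\leq1$, the hypothesis on $m$ forces $\Gamma^{C_0}\leq n$. Thus $\max\{\eta,1/n\}\leq\zeta$.

We write $\cO(x)$ for a matrix of adapted norm at most $\Gamma^Cx$. No constant $C$ below depends on $t$ or on $C_0$. We choose $C_0$ last, so large that $\Gamma\geq\max\{2,\log(n)\}$ and
\[
\Gamma^C\zeta^{1/6}\leq1,\qquad n^C\alpha^{1/(16\kappa)}\leq1
\]
for each of the finitely many constants $C$ that occur. By \eqref{eq:N1}, a matrix of spectral norm at most $n^C\alpha$ is then $\cO(\zeta)$.

Define
\[
W_t=\frac1{\sqrt2}\begin{bmatrix}L_t\\R_t\end{bmatrix},\qquad U_\pm=\frac1{\sqrt2}\begin{bmatrix}U\\\pm V\end{bmatrix},\qquad J=\begin{bmatrix}I&0\\0&-I\end{bmatrix}.
\]
Then $JU_+=U_-$, $U_+^*U_-=0$, and
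\[
W_{t+1}=(I+\eta\wh G_t)W_t,\qquad\wh X=U_+\Sigma U_+^*-U_-\Sigma U_-^*,\qquad\wh X_t=W_tW_t^*-JW_tW_t^*J .
\]

\medskip\noindent\textbf{Step 1: the signal part of the initialization.}
Let $Y=p^{-1}\cP_\Omega(X)$, and let
\[
\wt P=\frac12\begin{bmatrix}\wt U\wt U^*&\wt U\wt V^*\\\wt V\wt U^*&\wt V\wt V^*\end{bmatrix},\qquad\Phi=\wt PU_+(U_+^*\wt PU_+)^{-1/2}.
\]
The columns of $\Phi$ are orthonormal and span an invariant subspace of $\wh Y$. If $\wt X$ is not a uniquely defined rank $r$ matrix, or if the inverse does not exist, set $\Phi=U_+$ instead.

Since $\Phi$ depends only on $\Omega$, the conditional law of $A_0=\Phi^*W_0$ given $\Omega$ is always that of an $r\times k$ matrix with independent $N(0,\alpha^2/(2k))$ entries. Hence \emph{$A_0$ is independent of $\Omega$}. Apply Thm.~\ref{thm:gauss} with $x=\sqrt{2k/\xi}$, and Markov's inequality with $\E\|W_0\|_F^2=n\alpha^2$. With probability at least $1-2\xi^{k-r+1}-n^{-10}$,
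\begin{equation}\label{eq:A0}
\alpha/\Gamma\leq\sigma_r(A_0)\leq\|A_0\|\leq\Gamma\alpha
\end{equation}
and $\|W_0\|\leq n^6\alpha$.

\medskip\noindent\textbf{Step 2: reference matrices and the choice of norm.}
Fix $A_0$ satisfying \eqref{eq:A0}, and let $M_0=(A_0A_0^*)^{-1}-\Sigma^{-1}$. The eigenvalues of $\alpha^2M_0$ lie in $[\Gamma^{-2}/2,\Gamma^2]$. Put
\[
\bar S_t=\big(\Sigma^{-1}+e^{-\eta t\Sigma}M_0e^{-\eta t\Sigma}\big)^{-1},\qquad\Upsilon_t=I-\eta(\Sigma-\bar S_t).
\]
Then $0\prec\bar S_t\preceq\Sigma$ and $\|\Upsilon_t\|\leq1$. As a function of $\eta t$, the matrix $\bar S_t$ solves the Riccati equation $S'=\Sigma S+S\Sigma-2S^2$, and so it is $4$-Lipschitz.

For $t\geq t_0$, the directions that have grown to unit size by time $t$ are roughly those with singular value above $\ell/(\eta t)$. Let $\theta=\theta(t)\in[0,4]$ be this number rounded down to a multiple of $1/\Gamma$. Then $\alpha^2\leq e^{-2\eta t\theta}\leq e^{30}\alpha^2$. Let $\Theta=\theta I-\Sigma$, let $\Pi_+$ be the diagonal projector onto the coordinates where $\Theta\geq0$, and let $\Pi_-=I-\Pi_+$. For $0\leq s\leq t$ define
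\[
\bar Z_s=e^{-\eta s|\Theta|}\Pi_++e^{-\eta(t-s)|\Theta|}\Pi_-,\qquad\Xi_t=e^{-2\eta t\theta}\bar Z_0M_0\bar Z_0+\bar Z_t\Sigma^{-1}\bar Z_t .
\]
The dependence of $\bar Z_s$ on $t$ is suppressed. We have $\bar Z_s=e^{\eta\Theta}\bar Z_{s+1}$ and $\bar Z_0^2+\bar Z_t^2\succeq I$. Consequently
\begin{equation}\label{eq:Xi}
\bar S_t=\bar Z_t\,\Xi_t^{-1}\bar Z_t,\qquad\|\Xi_t^{-1}\|\leq2\Gamma^2.
\end{equation}

Consider all the matrices
\begin{equation}\label{eq:family}
\alpha^2M_0,\qquad e^{-\eta s\Sigma},\qquad\bar S_t,\qquad\Upsilon_s\Upsilon_{s+1}\cdots\Upsilon_t,\qquad e^{-\eta s|\Theta|}\Pi_\pm,\qquad\Xi_t^{-1}.
\end{equation}
There are at most $4\Gamma+1$ values of $\theta$. For each value, every family in \eqref{eq:family} is bounded by $\Gamma^C$ and is a $\Gamma^C$-Lipschitz function of at most two parameters $\eta s,\eta t\in[0,15\Gamma]$. Therefore the union of these families and $\cM_0$, divided by $\Gamma^C$, is a $\Gamma^C$-thin set $\cM$.

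The set $\cM$ depends on $A_0$ but not on $\Omega$. By Step 1 we may apply Thm.~\ref{thm:norm} conditionally on $A_0$, with $\vep=\zeta$. This adds $n^{-10}$ to the failure probability, and the rest of the proof is deterministic. Every matrix in \eqref{eq:family} is now $\cO(1)$, and \eqref{eq:gamma} holds with $\gamma=\Gamma^C$. By \eqref{eq:init} and Lem.~\ref{lem:factors}, $\wt P=U_+U_+^*+\cO(\zeta)$. So the exceptional case in the definition of $\Phi$ does not occur, and the binomial series gives
\[
\Phi=U_++\cO(\zeta).
\]

\medskip\noindent\textbf{Step 3: the induction hypothesis.}
Let $A_t=\Phi^*W_t$ and $S_t=A_tA_t^*$. Starting from $F_0=\Phi$, define
\[
\Lambda_t=\Phi^*(I+\eta\wh G_t)F_t,\qquad F_{t+1}=(I+\eta\wh G_t)F_t\Lambda_t^{-1},\qquad N_t=W_t-F_tA_t .
\]
The invertibility of $\Lambda_t$ is part of the induction. We have $\Phi^*F_t=I$ and $\Phi^*N_t=0$, and hence $\Phi^*\wh YN_t=0$. It follows that
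\begin{equation}\label{eq:rec}
A_{t+1}=\Lambda_tA_t+\eta B_t,\qquad N_{t+1}=(I+\eta\wh G_t)N_t-\eta F_{t+1}B_t,
\end{equation}
where $B_t=\Phi^*\wh G_tN_t=\Phi^*(\wh G_t-\wh Y)N_t$. We claim that for all $t\leq2t_*$,
\begin{gather}
\dn{F_t-U_+}\leq\zeta^{2/3},\qquad\dn{S_t-\bar S_t}\leq\zeta^{2/3},\label{eq:H1}\\
\|N_t\|\leq(1+\eta\zeta^{1/2})^t\,n^6\alpha,\qquad\sigma_r(A_t)\geq(1-\eta\zeta^{1/2})^t\Big(1+\frac\eta{2\kappa}\Big)^{\min\{t,t_0\}}\frac\alpha\Gamma .\label{eq:H2}
\end{gather}
The factors $(1\pm\eta\zeta^{1/2})^t$ lie in $[1/2,2]$. The claim holds for $t=0$. Assume that it holds at all times up to $t<2t_*$. The one-step estimates below use only this assumption, so they hold at all these times with the same constants.

We have $W_tW_t^*=F_tS_tF_t^*+\cO(\zeta)$. Thus $E_t=\cO(1)$ and $\mn{\cD(E_t)}\leq\Gamma^C\zeta$, so
\begin{equation}\label{eq:G}
\mn{\wh G_t-(\wh X-F_tS_tF_t^*+JF_tS_tF_t^*J)}\leq\Gamma^C\zeta .
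\end{equation}
In particular,
\begin{equation}\label{eq:Gop}
\big\|\wh G_t-U_+(\Sigma-\bar S_t)U_+^*+U_-(\Sigma-\bar S_t)U_-^*\big\|\leq\Gamma^C\zeta^{2/3},\qquad\|\wh G_t\|\leq2 .
\end{equation}
Put $\Delta_t=F_t-U_+$ and $K_t=U_-^*\Delta_t$. Note that $U_+^*\Delta_t=(U_+-\Phi)^*F_t=\cO(\zeta)$, and that a product with two factors of size $\zeta^{2/3}$ is $\cO(\zeta)$. Hence $F_t^*F_t=I+\cO(\zeta)$ and $F_t^*JF_t=K_t+K_t^*+\cO(\zeta)$. Now \eqref{eq:G} gives
\begin{equation}\label{eq:GF}
\wh G_tF_t=U_+\Sigma-F_tS_t+U_-\big(\bar S_t(K_t+K_t^*)-\Sigma K_t\big)+\cO(\zeta).
\end{equation}
Multiply by $\Phi^*$ and use $\eta\leq\zeta$. We find that $\Lambda_t$ is invertible, with
\begin{equation}\label{eq:Lambda}
\Lambda_t^{\pm1}=I\pm\eta(\Sigma-S_t)+\eta\,\cO(\zeta).
\end{equation}

\medskip\noindent\textbf{Step 4: the subspace.}
By \eqref{eq:GF} and \eqref{eq:Lambda},
\begin{align}
\Delta_{t+1}&=\Delta_t-\eta\Delta_t\Sigma+\eta U_-\big(\bar S_t(K_t+K_t^*)-\Sigma K_t\big)+\eta\,\cO(\zeta),\label{eq:Delta}\\
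K_{t+1}&=K_t-\eta(\Sigma K_t+K_t\Sigma)+\eta\bar S_t(K_t+K_t^*)+\eta\,\cO(\zeta).\label{eq:K}
\end{align}
This system is triangular, and $\Delta_0=\cO(\zeta)$. Adding \eqref{eq:K} to its transpose gives
\[
K_{t+1}+K_{t+1}^*=\Upsilon_t(K_t+K_t^*)\Upsilon_t+\eta\,\cO(\zeta).
\]
Unroll this recursion. The products of the $\Upsilon_s$ are $\cO(1)$ and $\eta t\leq15\Gamma$, so $K_s+K_s^*=\cO(\zeta)$ for all $s\leq t+1$. Then \eqref{eq:K} reads $K_{s+1}=e^{-\eta\Sigma}K_se^{-\eta\Sigma}+\eta\,\cO(\zeta)$, and unrolling gives $K_s=\cO(\zeta)$. Finally \eqref{eq:Delta} reads $\Delta_{s+1}=\Delta_se^{-\eta\Sigma}+\eta\,\cO(\zeta)$, so $\Delta_{t+1}=\cO(\zeta)$. This proves the first bound in \eqref{eq:H1} at time $t+1$.

\medskip\noindent\textbf{Step 5: the remainder.}
We have $U_+^*N_t=(U_+-\Phi)^*N_t$ and $\Phi^*U_-=\cO(\zeta)$. Since $\Sigma-\bar S_t\succeq0$, \eqref{eq:Gop} gives
\[
\|B_t\|\leq\Gamma^C\zeta^{2/3}\|N_t\|,\qquad\|(I+\eta\wh G_t)N_t\|\leq(1+\eta\Gamma^C\zeta^{2/3})\|N_t\|.
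\]
With \eqref{eq:rec}, this proves the first bound in \eqref{eq:H2} at time $t+1$.

For $s\leq\min\{t+1,t_0\}$ we have $\|W_s\|\leq e^{2\eta s}n^6\alpha\leq2n^6\sqrt\alpha$. Also $\|\bar S_s\|\leq e^{2\eta s}\|M_0^{-1}\|$ and $G_s-Y=-p^{-1}\cP_\Omega(X_s)$. Hence
\begin{equation}\label{eq:early}
\|S_s\|+\|\bar S_s\|+\|G_s-Y\|\leq n^C\alpha\qquad\text{for }s\leq\min\{t+1,t_0\}.
\end{equation}
If $t\leq t_0$, then $\|B_t\|\leq n^C\alpha^2$ by \eqref{eq:early}, while $\sigma_r(A_t)\geq\alpha/(2\Gamma)$. If $t>t_0$, then $\|B_t\|\leq2n^6\alpha$, while $\sigma_r(A_t)\geq\alpha^{1-1/(16\kappa)}/(2\Gamma)$. In both cases
\begin{equation}\label{eq:B}
\|B_t\|\leq n^{-10}\sigma_r(A_t).
\end{equation}
By \eqref{eq:rec}, \eqref{eq:Lambda} and \eqref{eq:B},
\[
\sigma_r(A_{t+1})\geq\big(1+\eta\,\sigma_r(\Sigma-\bar S_t)-\eta\zeta^{1/2}\big)\sigma_r(A_t).
\]
For $t<t_0$ we have $\sigma_r(\Sigma-\bar S_t)\geq1/(2\kappa)$ by \eqref{eq:early}. The second bound in \eqref{eq:H2} follows at time $t+1$.

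\medskip\noindent\textbf{Step 6: the Gram matrix.}
Let $S'=\Lambda_tS_t\Lambda_t^*$ and $\Lambda_t'=S_{t+1}^{1/2}S'^{-1/2}\Lambda_t$, so that $S_{t+1}=\Lambda_t'S_t\Lambda_t'^*$. Theorem~\ref{thm:AY} gives $\|S_{t+1}^{1/2}-S'^{1/2}\|\leq\sqrt2\,\eta\|B_t\|_F$. With \eqref{eq:B} we get $\|\Lambda_t'-\Lambda_t\|\leq C\eta n^{-9}$, and so $\Lambda_t'=\Lambda_t+\eta\,\cO(\zeta)$ by \eqref{eq:N1}. Put $\Psi_t=(I+2\eta S_t)^{-1/2}\Lambda_t'^{-1}$. Then
\[
S_{t+1}^{-1}=\Psi_t^*(S_t^{-1}+2\eta I)\Psi_t,\qquad\Psi_t=e^{-\eta\Sigma}+\eta\,\cO(\zeta).
\]
The first identity is exact. The second holds because the terms $\pm\eta S_t$ cancel, by \eqref{eq:Lambda}. It implies $\Psi_t^*(\Sigma^{-1}+2\eta I)\Psi_t=\Sigma^{-1}+\eta\,\cO(\zeta)$. Therefore $M_t=S_t^{-1}-\Sigma^{-1}$ satisfies
\begin{equation}\label{eq:M}
M_{t+1}=\Psi_t^*M_t\Psi_t+\eta\,\cO(\zeta).
\end{equation}

Write $\tau=t+1$. If $\tau\leq t_0$, the second bound in \eqref{eq:H1} at time $\tau$ follows from \eqref{eq:early}. So let $\tau>t_0$, and put $\Psi_{s,\tau}=\Psi_s\cdots\Psi_{\tau-1}$. Expand this product in the differences $\Psi_u-e^{-\eta\Sigma}$. Every power of $e^{-\eta\Sigma}$ that occurs is $\cO(1)$, so $\dn{\Psi_{s,\tau}}\leq\Gamma^C(1+\eta\Gamma^C\zeta)^{\tau}\leq2\Gamma^C$. Unrolling \eqref{eq:M} gives
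\begin{equation}\label{eq:Sinv}
S_\tau^{-1}=\Sigma^{-1}+\Psi_{0,\tau}^*M_0\Psi_{0,\tau}+\cO(\zeta).
\end{equation}

The middle term can have both very large and very small eigenvalues, so we change basis before inverting. Take $\theta$, $\Theta$, $\Pi_\pm$ and $\bar Z_s$ from Step 2 for the final time $\tau$. Put $\Psi_u'=e^{\eta\theta}\Psi_u-e^{\eta\Theta}=\eta\,\cO(\zeta)$, and consider the linear system
\[
Z_s=\bar Z_s+\sum_{u=s}^{\tau-1}e^{-\eta(u-s)|\Theta|}\Pi_-\Psi_u'Z_{u+1}-\sum_{u=0}^{s-1}e^{-\eta(s-u)|\Theta|}\Pi_+\Psi_u'Z_{u+1},\qquad0\leq s\leq\tau .
\]
In the norm $\max_s\dn{Z_s}$, the two sums define an operator of norm at most $\Gamma^C\zeta$. So the system has a solution with $Z_s=\bar Z_s+\cO(\zeta)$. Subtracting $e^{\eta\Theta}$ times the equation for $s+1$ from the equation for $s$ leaves $Z_s-e^{\eta\Theta}Z_{s+1}=\Psi_s'Z_{s+1}$. That is, $Z_s=e^{\eta\theta}\Psi_sZ_{s+1}$, and so $\Psi_{0,\tau}Z_\tau=e^{-\eta\tau\theta}Z_0$. By \eqref{eq:Sinv},
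\[
Z_\tau^*S_\tau^{-1}Z_\tau=Z_\tau^*\Sigma^{-1}Z_\tau+e^{-2\eta\tau\theta}Z_0^*M_0Z_0+\cO(\zeta)=\Xi_\tau+\cO(\zeta).
\]
Since $\Xi_\tau^{-1}=\cO(1)$, the right side is invertible, with inverse $\Xi_\tau^{-1}+\cO(\zeta)$. In particular $Z_\tau$ is invertible, and \eqref{eq:Xi} gives
\[
S_\tau=Z_\tau\big(\Xi_\tau^{-1}+\cO(\zeta)\big)Z_\tau^*=\bar S_\tau+\cO(\zeta).
\]
This proves the second bound in \eqref{eq:H1} at time $t+1$ and completes the induction.

\medskip\noindent\textbf{Step 7: local convergence.}
Let $t_1=\lceil2\kappa\ell/\eta\rceil$. For $t\geq t_1$ we have $\|\bar S_t-\Sigma\|\leq e^{-2\eta t/\kappa}\|M_0\|\leq\Gamma^2\alpha^2$. By \eqref{eq:H1} and \eqref{eq:H2},
\[
W_tW_t^*=U_+\Sigma U_+^*+\cO(\zeta^{2/3}),\qquad\dn{W_tW_t^*-F_tS_tF_t^*}\leq n^C\alpha\qquad(t_1\leq t\leq2t_*).
\]
The blocks of $2W_tW_t^*$ are $L_tL_t^*$, $X_t$, $X_t^*$ and $R_tR_t^*$, and $F_tS_tF_t^*$ has rank $r$. In the notation of Lem.~\ref{lem:local}, it follows that $e_t,b_t\leq\Gamma^C\zeta^{2/3}\leq\delta^2$ on this interval, and that part (a) applies with $\omega=n^C\alpha$. Since $(1-\frac\eta{4\kappa})^{t_*-t_1}\leq\alpha$, we obtain $\|E_t\|_F\leq n^C\alpha\leq\sqrt\alpha$ for $t_*\leq t\leq2t_*$.

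If $k=r$, then Lem.~\ref{lem:local}(b) applies from time $t_1$ and gives the last assertion. \qed

\section{Conclusion and Future Direction}\label{sec:concl}
For well conditioned matrices, the standard nonconvex algorithms need no more entries in order of magnitude than nuclear norm minimization. Up to logarithmic factors, this remains true for overparameterized gradient descent from a small random start. In each case the randomness of $\Omega$ enters only through Thm.~\ref{thm:norm}.

Several questions remain. Our bounds are polynomial in $\kappa$. We have not optimized $C_0$, and the initialization and stepsize in Thm.~\ref{thm:two} are much smaller than those used in practice. For $k>r$ that theorem controls a window of iterations and says nothing about the limit $t\to\infty$. For a random start with $k=r$ we do not obtain linear dependence on the rank, because a square Gaussian matrix is badly conditioned. It would also be useful to extend the adapted norm to noisy observations and to the structured measurements of phase retrieval and blind deconvolution.

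\appendix
\section{Supplementary Results}
\begin{theorem}[{\cite[Prop.~A.3]{HMT}, \cite[Thm.~II.13]{DS}}]\label{thm:gauss}
Let $G$ be an $r\times k$ standard Gaussian matrix with $k\geq r$. For $0<\xi<1$ and $x>0$,
\[
\mathbb P\Big[\sigma_r(G)\leq\frac{\xi(k-r+1)}{e\sqrt k}\Big]\leq\xi^{k-r+1},\qquad\mathbb P\big[\|G\|\geq2\sqrt k+x\big]\leq e^{-x^2/2}.
\]
\end{theorem}
The first bound is stated in \cite{HMT} for $r\geq2$. For $r=1$ it follows from the Chernoff bound $\mathbb P[\chi_k^2\leq yk]\leq(ey)^{k/2}$, $0<y<1$.

\begin{theorem}[\cite{AY}]\label{thm:AY}
For matrices $A,B$ of the same size, $\|(AA^*)^{1/2}-(BB^*)^{1/2}\|_F\leq\sqrt2\,\|A-B\|_F$.
\end{theorem}

\section{Proofs of Technical Lemmas}\label{app:lemmas}
\subsection{Proof of Lemma~\ref{lem:graph}}
If $N=0$, the sum factors and has norm at most one. Let $N\geq1$, and let $c_j$ be the $j$-th cumulant of an entry of $H$. Then $c_1=0$. On $|z|\leq1/2$ we have $|\log(1+p(e^z-1))|\leq2p$, so Cauchy's estimate gives $|c_j|\leq2^{j+1}j!\,\vep^{-j}p^{1-j}$.

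The entries of $H$ are independent. By the moment--cumulant formula, the expectation in the lemma equals
\[
\sum_\pi\Big(\prod_{B\in\pi}c_{|B|}\Big)Y_\pi .
\]
Here $\pi$ runs over the partitions of the edges into blocks of size at least two. The matrix $Y_\pi$ is the sum of $P^1_{j_1}\cdots P^v_{j_v}$ over the labelings in which the edges of each block have equal tail labels and equal head labels.

These equalities divide the vertices into $v'$ classes, whose labels are summed without restriction. Suppose that $\pi$ has $b$ blocks and the graph has $g$ components. Then $v\geq N-1+g$. The graph on the classes with one edge for each block has at most $g$ components, so $v'\leq b+g$. Hence $v-v'\geq N-b-1$.

We next show that $\|Y_\pi\|\leq\beta^{v-v'}$. For a class with one vertex, replace its factor by $\sum_jP^x_j$, which has norm at most one. Give each class with $a\geq2$ vertices its own auxiliary tensor factor $\R^n$. In the order of the product, replace its first, its intermediate and its last factors by
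\[
\sum_jP_j^x\otimes e_1e_j^*,\qquad\sum_jP_j^x\otimes e_je_j^*,\qquad\sum_jP_j^x\otimes e_je_1^*,
\]
respectively. Here $e_j$ is the standard basis of $\R^n$, and each operator acts as the identity on the other auxiliary factors. The product of all these operators is $Y_\pi$ tensored with copies of $e_1e_1^*$. The three displayed operators have norms at most $\sqrt\beta$, $\beta$ and $\sqrt\beta$, so the class contributes $\beta^{a-1}$. Thus $\|Y_\pi\|\leq\beta^{v-v'}\leq\beta^{N-b-1}$.

The sum of $\prod_B|B|!$ over all partitions into $b$ blocks is $\binom{N-1}{b-1}N!/b!\leq\binom{N-1}{b-1}N^{N-b}$. Since $b\leq N/2$ and $N\beta\leq p$, the norm of the expectation is at most
\[
\frac1\beta\Big(\frac4\vep\Big)^N\sum_{b\leq N/2}\binom{N-1}{b-1}\Big(\frac{N\beta}p\Big)^{N-b}\leq\frac1\beta\Big(\frac{64N\beta}{\vep^2p}\Big)^{N/2}\leq\frac1\beta .
\]

\subsection{Proof of Lemma~\ref{lem:ht}}
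Choose an absolute constant $C_1\geq1$ with $\dn{\wh X^\dagger}\leq C_1/\smin$, and let $\rho=\smin/(2C_1)$. For $0<|z|\leq\rho$,
\[
z(z-\wh X)^{-1}=I+K(z),\qquad K(z)=-P_{\wh X}-\sum_{j\geq1}z^j(\wh X^\dagger)^j,\qquad\dn{K(z)}\leq C .
\]
On the circle $|z|=\rho$, the Neumann series gives
\begin{equation}\label{eq:res}
z(z-\wh X-\wh\Delta)^{-1}=\sum_{j\geq0}z^{-j}(I+K)\big(\wh\Delta(I+K)\big)^j=\sum_{j\geq0}z^{-j}\wh\Delta^j+K(z)+R(z).
\end{equation}
Here $R(z)$ collects the products that contain both $K$ and $\wh\Delta$. In each such product, bound one factor $K$ in the adapted norm and all other factors in the multiplier norm. For small $c$ this gives
\[
\dn{R(z)}\leq\sum_{j\geq1}C^{j+1}(\mn\Delta/\rho)^j\leq C\mn\Delta/\smin .
\]
By Weyl's inequality, exactly $r$ singular values of $X+\Delta$ exceed $\rho$, and the others are smaller than $\rho$. So $Z$ is unique and has rank $r$. Integrating \eqref{eq:res} over the circle against $dz/(2\pi i)$ and against $dz/(2\pi iz)$ gives
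\[
\wh X+\wh\Delta-\wh Z=\wh\Delta+\frac1{2\pi i}\oint R(z)\,dz,\qquad I-P_{\wh Z}=I-P_{\wh X}+\frac1{2\pi i}\oint R(z)\frac{dz}z .
\]
The diagonal blocks of $P_{\wh Z}$ are $P_Z$ and $P_{Z^*}$, so both bounds follow.

\subsection{Proof of Lemma~\ref{lem:local}}
Let $D_U=I-2\eta U\Sigma U^*$, $D_V=I-2\eta V\Sigma V^*$ and $\cL(E)=\frac12(D_UE+ED_V)$. The map $\cL$ commutes with $\cP_T$, and $D_U^i=UD^iU^*+(I-UU^*)$, with a similar formula for $D_V^i$. For $E\in T$ we have $(I-UU^*)E(I-VV^*)=0$. So \eqref{eq:gamma} gives $\dn{D_U^iED_V^{j-i}}\leq C\gamma^2(\lambda^i+\lambda^{j-i})\dn E$. By the binomial theorem,
\begin{equation}\label{eq:Lpow}
\dn{\cL^j(E)}\leq C\gamma^2\rho^j\dn E\qquad\text{for }E\in T,\qquad\text{where }\rho=\frac{1+\lambda}2=1-\frac\eta{2\kappa}.
\end{equation}

(a) Multiplying the two updates in Alg.~\ref{alg:gd} gives
\[
E_{t+1}=E_t-\eta(L_tL_t^*G_t+G_tR_tR_t^*)-\eta^2G_tX_t^*G_t .
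\]
Since $\mn{G_t-E_t}\leq\vep e_t$, it follows that
\begin{equation}\label{eq:onestep}
\dn{E_{t+1}-\cL(E_t)}\leq C\eta\delta e_t.
\end{equation}
Let $Z$ have rank at most $r$, with $\dn{Z-X_t}\leq\omega$. Then
\[
(\cI-\cP_T)(X-Z)=(I-UU^*)(P_Z-UU^*)(X-Z)(I-VV^*).
\]
By Lem.~\ref{lem:ht}, this matrix has adapted norm at most $C\kappa\delta(e_t+\omega)$. For small $c$ we conclude that $e_t\leq2y_t+C\omega$, where $y_t=\dn{\cP_T(E_t)}$.

Apply $\cP_T$ to the recursion in \eqref{eq:onestep} and unroll it. By \eqref{eq:Lpow}, $y_t\leq u_t$, where
\[
u_t=C\gamma^2\rho^{t-t_1}e_{t_1}+C\gamma^2\eta\delta\sum_{s=t_1}^{t-1}\rho^{t-1-s}(y_s+\omega).
\]
For small $c$ we have $C\gamma^2\delta\leq1/(4\kappa)$, and so $u_{t+1}\leq(1-\frac\eta{4\kappa})u_t+\frac\eta{4\kappa}\omega$. This proves (a).

(b) Suppose that $e_s,b_s\leq\delta$ for $t_1\leq s\leq t$, so that (a) applies with $\omega=0$. We have
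\[
L_{s+1}L_{s+1}^*-L_sL_s^*=\eta(G_sX_s^*+X_sG_s^*)+\eta^2G_sR_sR_s^*G_s^*,
\]
and a similar identity for $R$. Thus $b_{s+1}\leq b_s+C\eta e_s$. Summing gives $b_{t+1}\leq\delta/2+C\gamma^2\kappa\delta^2\leq\delta$. By \eqref{eq:onestep}, also $e_{t+1}\leq Ce_t\leq C\gamma^2\delta^2\leq\delta$. By induction, the hypotheses of (a) hold for all $t\geq t_1$.

\subsection{Proof of Lemma~\ref{lem:factors}}
Let $A=U\Sigma U^*+\kappa^{-1}(I-UU^*)$ and $\wt A=\wt U\wt\Sigma\wt U^*+\kappa^{-1}(I-\wt U\wt U^*)$. By \eqref{eq:init}, the matrix
\[
B=\wt A^2-A^2=\wt X\wt X^*-XX^*-\kappa^{-2}(\wt U\wt U^*-UU^*)
\]
has adapted norm at most $C\vep$.

Let $\mathcal A(S)=AS+SA$. By \eqref{eq:gamma}, $\mn{(I-2\eta A)^j}\leq C\gamma\lambda^j$. The binomial expansion used for \eqref{eq:Lpow} then shows that $(\cI-\eta\mathcal A)^j$ has norm at most $C\gamma^2\lambda^j$ with respect to $\dn\cdot$. So $\mathcal A^{-1}=\eta\sum_j(\cI-\eta\mathcal A)^j$ has norm at most $C\gamma^2\kappa$.

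By the assumption on $\vep$, the map $S\mapsto\mathcal A^{-1}(B-S^2)$ is a contraction of the ball of symmetric matrices with $\dn S\leq C\gamma^2\kappa\vep$. Its fixed point satisfies $(A+S)^2=\wt A^2$ and $\|S\|<1/\kappa$. Thus $A+S$ is positive definite, and so it equals $\wt A$. Since
\[
\wt U\wt\Sigma\wt U^*-U\Sigma U^*=S+\kappa^{-1}(\wt U\wt U^*-UU^*),
\]
the bound for $U$ follows from \eqref{eq:init}. The bound for $V$ is proved in the same way.

Finally, $\mn{A^{-1}}\leq C\kappa$ and $\dn S\leq Cc/\kappa$, so a Neumann series gives $\mn{\wt A^{-1}}\leq C\kappa$. The last bound follows from the identity $\wt U\wt V^*-UV^*=\wt A^{-1}(\wt X-X-SUV^*)$.

\end{document}
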